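\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{microtype}
\usepackage{enumerate}
\usepackage{thmtools,thm-restate}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\girth}{girth}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\arb}{arb}
\DeclareMathOperator{\wcol}{wcol}

\begin{document}

\title{Path degeneracy, cubic cages, and complete minors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We sharpen, from below and from above, the bounds of Lin and Ossona de Mendez on the girth that forces $p$-path degeneracy. The leading constant of their lower bounds is raised from $8/3$ to $3$, both for classes with polynomial expansion and for proper minor-closed classes. For $K_k$-minor free graphs we obtain the upper bound $(4\log_2k+O(1))(p-1)$ that they conjectured. Two results on graphs with large girth underlie these bounds. First, there are cubic graphs with girth at least $g$ and order $O(2^{2g/3})$, which improves the bound $O(2^{3g/4})$ of Biggs, Hoare, and Weiss. Second, minimum degree $3$ and girth $g$ force a complete minor of order $\Omega(2^{g/4})$, which improves a bound of K\"uhn and Osthus by a factor $\sqrt g$.
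\end{abstract}
\maketitle

\section{Introduction}

Path degeneracy is a standard tool for coloring sparse graphs with large girth; Ne\v set\v ril and Ossona de Mendez \cite{NO} linked it to the expansion of a class. We use the version studied by Lin and Ossona de Mendez \cite{LO}. For $p\ge2$, call a graph \emph{$p$-path degenerate} if it can be emptied by repeating two operations: removing a vertex of degree at most one, and removing the interior of a path of length at least $p$ whose internal vertices have degree two.

We write $|G|$ and $\|G\|$ for the numbers of vertices and edges of $G$. Let $\nabla_r(G)$ be the largest value of $\|H\|/|H|$ over the minors $H$ of $G$ whose branch sets have radius at most $r$. The \emph{expansion} of a class $\mathscr C$ is the function $r\mapsto\sup_{G\in\mathscr C}\nabla_r(G)$. We are interested in the threshold
\[
g(\mathscr C,p)=\sup\{\girth(G)\colon G\in\mathscr C\text{ is not $p$-path degenerate}\},
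\]
which is denoted by $g(K_k,p)$ when $\mathscr C$ consists of all $K_k$-minor free graphs.

The main results of \cite{LO} locate this threshold within a factor $3/2+o(1)$.
\begin{itemize}
\item If the expansion is $O(r^b)$, then $g(\mathscr C,p)\le(4+o(1))bp\log_2p$. Some such class reaches $(\frac83-o(1))bp\log_2p$ for infinitely many $p$.
\item If $\mathscr C$ is minor-closed with maximum average degree $d$, then $g(\mathscr C,p)\le(4\log_2d+O(1))(p-1)$. For arbitrarily large $d$, some such class reaches $(\frac83\log_2d-O(1))(p-1)$.
\item With the lower bound holding for infinitely many $k$,
\[
\tfrac83\log_2k-O(1)\le\frac{g(K_k,p)}{p-1}\le4\log_2k+2\log_2\log_2k+O(1).
\]
\end{itemize}

\subsection{Our results}

We begin with polynomial expansion, where we replace $8/3$ by $3$ and cover every value of $p$.

\begin{restatable}{theorem}{ThmPol}\label{th:pol}
For every real $b>0$, some class $\mathscr C$ with expansion $O(r^b)$ satisfies
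\[
g(\mathscr C,p)\ge3b(p-1)\log_2(p\log_2p)\qquad\text{for all }p\ge2.
\]
\end{restatable}

The same gain is available for minor-closed classes. Let $\mathscr C_d$ be the class of the graphs all of whose minors have average degree at most $d$.

\begin{restatable}{theorem}{ThmMC}\label{th:mc}
There is a constant $C$ such that, for all reals $d\ge3$ and all integers $p\ge2$,
\[
g(\mathscr C_d,p)\ge(3\log_2d-C)(p-1).
\]
\end{restatable}

When a complete minor is excluded, we improve both bounds.

\begin{restatable}{theorem}{ThmKk}\label{th:kk}
There is a constant $C$ such that, for all integers $k\ge5$ and $p\ge2$,
\[
(3\log_2k-C)(p-1)\le g(K_k,p)\le(4\log_2k+C)(p-1).
\]
\end{restatable}

Conjecture 1.9 of \cite{LO} states that $g(K_k,p)=(4\log_2k+O(1))(p-1)$. Theorem~\ref{th:kk} proves its upper half. Its lower half remains open; we show in Remark~\ref{rem:moore} that it would require graphs within a constant factor of the Moore bound.

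The constant $8/3$ comes from the sextet graphs of Biggs and Hoare \cite{BH}, which have order $O(2^{3g/4})$ for infinitely many girths $g$, as proved by Weiss \cite{W}. Diestel and Rempel \cite{DR} had already used this estimate to bound minors. Our lower bounds come from smaller cubic graphs.

\begin{restatable}{theorem}{ThmCage}\label{th:cage}
There is a constant $C_0$ such that, for every positive integer $g$, some connected cubic graph has girth at least $g$ and order at most $C_02^{2g/3}$.
\end{restatable}

In terms of their order $n$, these graphs have girth at least $\frac32\log_2n-O(1)$. Like the graphs of Lubotzky, Phillips, and Sarnak \cite{LPS}, they are congruence quotients of a Bruhat--Tits tree. The group we use is the special unitary group of a division algebra of degree three. Groups of this type are known from the study of Ramanujan bigraphs and complexes \cite{BC,DMZ}.

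The closest earlier result, which prompted our construction, is that of Double Agent \cite{DA}: for every prime power $q$, there are $(q^3+1)$-regular graphs with girth at least $\frac85\log_{q^3}n-O(1)$. Their degree is at least $9$, and the resulting order $O(q^{15g/8})$ is too large to improve the bounds of \cite{LO}. We know this work only through the statement in \cite[Lemma 5]{KR}. Its parameters suggest that it rests on a four-dimensional analogue of the determinant estimate in Lemma~\ref{lem:move}, so we claim no priority for that idea. We reach degree three by working at a ramified prime.

The upper bound in Theorem~\ref{th:kk} follows from the next theorem.

\begin{restatable}{theorem}{ThmClique}\label{th:clique}
There is a constant $c>0$ such that every graph with minimum degree at least $3$ and girth at least $g$ has a complete minor of order at least $c\,2^{g/4}$.
\end{restatable}

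K\"uhn and Osthus \cite{KO} obtained order $\Omega(2^{g/4}/\sqrt g)$, by finding a dense minor and applying the Kostochka--Thomason theorem to it. Theorem~\ref{th:clique} is optimal up to the value of $c$ if, as conjectured in \cite[p.~164]{B}, there are cubic graphs with arbitrarily large girth $g$ and order $O(2^{g/2})$.

Complete minors of order $\Omega(\sqrt n)$ are known to exist in random regular graphs \cite{FKO} and in bounded degree graphs with constant edge expansion \cite{KN}. The latter fact also follows from the recent proofs of the Alon--Seymour--Thomas separator conjecture \cite{CLS,Lin}. In the subgraphs available to us, the edge expansion is only known to be at least a negative power of $g$, so the separator theorem loses a power of $g$. Our proof uses the girth a second time to avoid this loss.

\subsection{Applications}

In \cite{LO}, path degeneracy is used to determine generalized arboricities and generalized acyclic chromatic indices, and to bound weak coloring numbers. For $K_k$-minor free graphs, Theorem~\ref{th:kk} removes the term $2\log_2\log_2k$ from the girth requirement in all three applications (Corollary~\ref{cor:app}).

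\subsection{Structure of the paper}

Section~\ref{sec:pre} lists the combinatorial results that we quote. In Section~\ref{sec:pd} we prove Theorems~\ref{th:cage} and~\ref{th:clique}, independently of each other, and then deduce the bounds on path degeneracy. Section~\ref{sec:app} gives the consequences for colorings.

\section{Preliminaries}\label{sec:pre}

Graphs are finite and simple, apart from the infinite tree of Section~\ref{sec:cage}. For disjoint sets $A,B$ of vertices, $e(A,B)$ counts the edges between them, and $\overline A$ is the complement of $A$. We take the depth $r$ in $\nabla_r$ to be an integer; allowing half-integers, as in \cite{LO}, does not affect a bound of the form $O(r^b)$. We put $\nabla(G)=\max_r\nabla_r(G)$. No attempt is made to optimize constants.

\begin{theorem}[Moore bound, \cite{AHL}]\label{th:ahl}
A graph with average degree at least $d\ge2$ and girth at least $g$ has at least $(d-1)^{g/2-1}$ vertices.
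\end{theorem}

\begin{theorem}[\cite{KO}]\label{th:ko}
For integers $k\ge1$ and $d\ge3$, minimum degree at least $d$ and girth at least $4k+3$ force a minor with minimum degree at least $(d-1)^{k+1}/48$.
\end{theorem}

\begin{theorem}\label{th:free}
Let $G$ be a $K_h$-minor free graph of order $n\ge2$. Then, with absolute implicit constants,
\begin{enumerate}[\rm(i)]
\item the average degree of $G$ is $O(h\sqrt{\log h})$ \cite{K,T};
\item one can delete $O(h\sqrt{n\log n})$ vertices of $G$ so that each remaining component has at most $2n/3$ vertices \cite{PRS}.
\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{H}]\label{th:haxell}
In a graph with maximum degree at most $\Delta\ge1$, every family of disjoint vertex sets of size at least $2\Delta$ has an independent transversal.
\end{theorem}

\begin{theorem}[Local lemma, see \cite{MR}]\label{th:lll}
Consider finitely many events. Assume that each event $A$ is mutually independent of the events outside some family $\mathcal D_A\ni A$, and that the probabilities of the members of $\mathcal D_A$ add up to at most $1/4$. Then, with positive probability, none of the events occurs.
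\end{theorem}

The \emph{lazy walk} on a connected graph stays in place with probability $1/2$, and otherwise moves to a uniformly random neighbor. We denote its transition matrix by $P$. Its stationary distribution $\pi$ is proportional to the degree.

\begin{theorem}[\cite{SJ}]\label{th:mix}
Assume that $e(A,\overline A)\ge2\Phi\sum_{v\in A}\deg v$ whenever $\pi(A)\le1/2$, where $\Phi>0$. Then, for all vertices $x,y$ and all $T\in\mathbb N$,
\[
\left|\frac{P^T(x,y)}{\pi(y)}-1\right|\le\frac{(1-\Phi^2/2)^T}{\min_v\pi(v)}.
\]
\end{theorem}

\section{Path degeneracy}\label{sec:pd}

We first recall how path degeneracy reduces to graphs with minimum degree three. We study such graphs in Sections~\ref{sec:cage} and~\ref{sec:clique}, and return to classes of graphs in Sections~\ref{sec:pol} and~\ref{sec:minor}.

\subsection{Basic facts}

Upper bounds rest on the following lemma.

\begin{lemma}[{\cite[Lemma 3.1]{LO}}]\label{lem:obs}
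If $G$ has girth at least $2p-1$ and is not $p$-path degenerate, then $G$ contains a subdivision of a graph with minimum degree at least $3$ in which every edge becomes a path of length at most $p-1$.
\end{lemma}

For lower bounds we subdivide cubic graphs, as in \cite[Sections 3.4 and 3.5]{LO}. Let $G^{(p)}$ be obtained from $G$ by turning every edge into a path of length $p-1$.

\begin{lemma}\label{lem:sub}
Let $G$ be a connected cubic graph and let $p\ge2$. Then $G^{(p)}$ has girth $(p-1)\girth(G)$, is not $p$-path degenerate, and satisfies
\[
\nabla(G^{(p)})\le1+\tfrac12\sqrt{|G|}\qquad\text{and}\qquad\nabla_r(G^{(p)})\le2^{1+r/(p-1)}.
\]
\end{lemma}
\begin{proof}
The value of the girth is clear, and neither removal operation applies to $G^{(p)}$.

Taking minors does not increase the dimension of the cycle space, so every minor $M$ of $G^{(p)}$ has $\|M\|-|M|\le|G|/2$. If $\lambda=\|M\|/|M|\ge1$, then $|M|\ge2\lambda$ gives $2\lambda(\lambda-1)\le|G|/2$. The first inequality follows.

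Let $j=\lfloor r/(p-1)\rfloor$. A connected subgraph of $G^{(p)}$ with radius at most $r$ contains at most $2(2^{j+1}-1)$ vertices of $G$, and thus at most $2^{j+2}$ edges leave it. This bounds the degrees in a minor at depth $r$ and gives the second inequality.
\end{proof}

\subsection{Small cubic graphs of large girth}\label{sec:cage}

We refer to \cite{R} for the standard facts on cyclic algebras and orders used below.

Let $E=\mathbb Q(i)$ and $M=E(2\cos\frac{2\pi}7)$. The extension $M/E$ is cyclic of degree $3$, with defining polynomial $X^3+X^2-2X-1$. Let $\sigma$ generate its Galois group; it commutes with complex conjugation. Put $a=(2+i)/(2-i)$. Identify $x\in M$ with the complex matrix $\diag(x,\sigma x,\sigma^2x)$, and let
\[
u=\begin{pmatrix}0&1&0\\0&0&1\\a&0&0\end{pmatrix},\qquad
\mathcal A=M\oplus Mu\oplus Mu^2.
\]
As $ux=\sigma(x)u$ and $u^3=a$, this is a cyclic algebra of degree $3$ over $E$. Its reduced norm and reduced trace are the determinant and the trace. Since $|a|=1$, the matrix $u$ is unitary, so $\mathcal A$ is closed under the conjugate transpose $X\mapsto X^*$.

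The defining polynomial is irreducible modulo $5$, so the prime $2+i$ is inert in $M$. The valuation at $2+i$ of a norm from $M^\times$ is therefore a multiple of $3$, and $a$ is not a norm. Hence \emph{$\mathcal A$ is a division algebra}.

Let $\mathbf G$ be the algebraic group over $\mathbb Q$ defined in $\mathcal A$ by $XX^*=1$ and $\det X=1$. Then $\mathbf G(\mathbb R)$ is the compact group $\mathrm{SU}(3)$.

Next, let $E_2=\mathbb Q_2(i)$. This is a ramified quadratic extension of $\mathbb Q_2$; we normalize its valuation by $\nu(1+i)=1$. The defining polynomial is also irreducible modulo $2$, so it defines an unramified extension of $E_2$, from which the unit $a$ is a norm. Thus $\mathcal A\otimes_EE_2$ is the algebra of $3\times3$ matrices over $E_2$, and $*$ is the adjoint with respect to a nondegenerate Hermitian form. Such a form in three variables over $E_2$ is isotropic, and hence is equivalent to a multiple of $x_1\bar y_3+x_2\bar y_2+x_3\bar y_1$. So $\mathbf G(\mathbb Q_2)$ is the special unitary group of this last form. Its diagonal elements are
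\[
t(\lambda)=\diag(\lambda,\ \bar\lambda/\lambda,\ 1/\bar\lambda)\qquad(\lambda\in E_2^\times).
\]
We need the classical description of its building.

\begin{theorem}[Bruhat and Tits; see {\cite[\S\S1.15, 2.10]{Tits}}, {\cite[Chapter 3]{KP}}]\label{th:bt}
The group $\mathbf G(\mathbb Q_2)$ acts on the $3$-regular tree $\mathcal T$ with compact open vertex stabilizers, and its vertex orbits are the two sides of the bipartition. An element without fixed vertices is conjugate to some $t(\lambda)$, and
\[
\min_{v}\dist(v,t(\lambda)v)=2|\nu(\lambda)|.
\]
\end{theorem}

\begin{remark}
The degree and the factor $2$ determine our exponent, so we indicate how to check them. By the general theory, the tree is biregular with degrees $q_1+1,q_2+1\ge3$, and $t(1+i)$ translates a line by a positive even amount $2j$. Conjugation by $t(1+i)$ then scales the Haar measure of the upper unitriangular subgroup by $(q_1q_2)^{\pm j}$. That subgroup is an extension of $E_2$ by $i\mathbb Q_2$, and $t(\lambda)$ acts on these two groups as multiplication by $\lambda^2/\bar\lambda$ and by $\lambda\bar\lambda$. For $\lambda=1+i$, each multiplication halves the measure. Hence $(q_1q_2)^j=4$, that is, $q_1=q_2=2$ and $j=1$.
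\end{remark}

Choose a $\mathbb Z[i]$-order $\Lambda_0$ of $\mathcal A$ that is stable under $*$, for instance the intersection of any order with its image. Let $\Lambda=\Lambda_0[\frac12]$. The characteristic polynomials of the elements of $\Lambda$ have coefficients in $\mathbb Z[i,\frac12]$. Define
\[
\Gamma=\mathbf G(\mathbb Q)\cap\Lambda,\qquad\Gamma_m=\Gamma\cap(1+11^m\Lambda)\quad(m\ge1).
\]
The group $\Gamma$ is $S$-arithmetic for $S=\{2,\infty\}$. As $\mathbf G(\mathbb R)$ is compact, $\mathbf G$ is anisotropic over $\mathbb Q$, and so $\Gamma\backslash\mathbf G(\mathbb Q_2)$ is compact \cite[\S5.4]{PR}. Consequently, $\Gamma$ has finitely many orbits on the vertices of $\mathcal T$.

\begin{lemma}\label{lem:index}
We have $[\Gamma:\Gamma_m]=O(11^{8m})$.
\end{lemma}
\begin{proof}
The space $V=\Lambda/11\Lambda$ has dimension $18$ over $\mathbb F_{11}$. In particular, $[\Gamma:\Gamma_1]$ is finite. For $m\ge1$, the map $1+11^mX\mapsto X$ induces a homomorphism from $\Gamma_m$ to $(V,+)$ with kernel $\Gamma_{m+1}$. By the equations defining $\mathbf G$, every $X$ in its image satisfies
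\[
X+X^*\equiv0\quad\text{and}\quad\tr X\equiv0\pmod{11}.
\]
Multiplication by $i$ exchanges the two eigenspaces of $*$ on $V$, so the first condition defines a subspace of dimension $9$. The scalar $i$ lies in this subspace and has trace $3i\not\equiv0$. Therefore $[\Gamma_m:\Gamma_{m+1}]\le11^8$.
\end{proof}

The next lemma is the reason for using a division algebra of degree three: $\det(\gamma-1)$ cannot vanish, and it is divisible by the cube of the level.

\begin{lemma}\label{lem:move}
Let $\ell=11^m$. For every $\gamma\in\Gamma_m\setminus\{1\}$ and every vertex $v$ of $\mathcal T$,
\[
\dist(v,\gamma v)\ge12\log_2\ell-12.
\]
\end{lemma}
\begin{proof}
Let $2k=\min_v\dist(v,\gamma v)$ and $z=\det(\gamma-1)$. As $\mathcal A$ is a division algebra, $z\ne0$. As $\gamma-1\in\ell\Lambda$, we have $z/\ell^3\in\mathbb Z[i,\frac12]$. As the complex eigenvalues of $\gamma$ have modulus one, $|z|\le8$.

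Being a reduced norm, $z$ can also be computed over $E_2$. If $k=0$, then $\gamma$ lies in a compact subgroup, and its eigenvalues are units. If $k>0$, then by Theorem~\ref{th:bt} its eigenvalues have valuations $k$, $0$, and $-k$. In both cases $\nu(z)\ge-k$.

It follows that $(1+i)^kz/\ell^3$ is a nonzero Gaussian integer. Its modulus is at least one, so $8\cdot2^{k/2}\ge\ell^3$, which is the claimed inequality.
\end{proof}

\ThmCage*
\begin{proof}
We may assume $g\ge3$. Take the least $m$ such that $\ell=11^m\ge2^{g/12+1}$. By Lemma~\ref{lem:move}, every element of $\Gamma_m\setminus\{1\}$ moves every vertex by at least $g$. Hence $\Gamma_m\backslash\mathcal T$ is a connected simple cubic graph with girth at least $g$. By Lemma~\ref{lem:index}, its order is $O(\ell^8)=O(2^{2g/3})$.
\end{proof}

\subsection{Complete minors of graphs of large girth}\label{sec:clique}

For an integer $L$, an \emph{$L$-expander} is a graph with at most $2^L$ vertices and maximum degree at most $L$, in which every vertex set $A$ satisfies
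\[
e(A,\overline A)\ge\min(|A|,|\overline A|)/L.
\]

The proof of Theorem~\ref{th:clique} goes as follows. We find an almost cubic $g^{O(1)}$-expander, contract it slightly, and split it into two parts. In the first part we color disjoint large trees so that any two colors are adjacent somewhere. In the second part we connect the trees of each color. As the trees are large, few connections are needed, and weak expansion suffices to make them.

We start with two general lemmas. The first one combines random walks with the local lemma, a method used for routing in expanders by Broder, Frieze, and Upfal \cite{BFU}.

\begin{lemma}\label{lem:link}
Let $L$ be sufficiently large and let $r\ge20\log_2L$ be an integer. In an $L$-expander with minimum degree at least $3$ and girth greater than $4r+1$, let $x_1,y_1,\dots,x_s,y_s$ be vertices at pairwise distance greater than $4r$. Then there are $s$ vertex-disjoint paths, the $j$th of which joins $x_j$ to $y_j$.
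\end{lemma}
\begin{proof}
Let $X$ be the set of the $2s$ given vertices. We consider lazy walks with $T=L^6$ steps. Theorem~\ref{th:mix} applies with $\Phi=1/(2L^2)$, and $\min_v\pi(v)\ge1/(L2^L)$. So any two such walks can be coupled to end at the same vertex with probability at least $9/10$.

For a nonempty $Y\subseteq X$, let $f_Y(v)=2^{-\min(\dist(v,Y),2r)}$. We claim that $Pf_Y\le f_Y+2^{-2r}$. This is clear at $v$ if $v\in Y$ or $\dist(v,Y)\ge2r$. Otherwise, as the balls of radius $2r$ around the vertices of $X$ are disjoint induced trees, one neighbor of $v$ is closer to $Y$ and all the others are farther. The average of $f_Y$ over the neighbors is then $f_Y(v)\bigl(2+\frac12(\deg v-1)\bigr)/\deg v\le f_Y(v)$. This proves the claim, and by induction
\begin{equation}\label{eq:drift}
P^\tau f_Y\le f_Y+\tau2^{-2r}\qquad(\tau\ge0).
\end{equation}
Put $\beta=(T+1)^22^{-r}$. We draw two consequences.
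\begin{enumerate}[(a)]
\item The walk from $x\in X$ comes within distance $r$ of $X\setminus\{x\}$ with probability at most $\beta$. Indeed, by \eqref{eq:drift} for $Y=X\setminus\{x\}$ and Markov's inequality, the probability of this at time $\tau$ is at most $(\tau+1)2^{-r}$.
\item If $\dist(v,X)>r$, then reversibility and \eqref{eq:drift} for $Y=X$ give
\[
\sum_{x\in X}\sum_{\tau=0}^TP^\tau(x,v)\le L\sum_{\tau=0}^T(P^\tau f_X)(v)\le L\beta.
\]
\end{enumerate}

Independently for each $j$, couple the walks from $x_j$ and $y_j$ as above. Condition on their ending at the same vertex and on neither of them realizing the event in (a). The event on which we condition has probability at least $\frac9{10}-2\beta\ge\frac12$. The visited vertices form a random connected set $R_j$ that contains $x_j$ and $y_j$ and has size at most $2T+2$.

For $j\ne j'$, the sets $R_j$ and $R_{j'}$ can only meet at distance greater than $r$ from $X$. Fixing $R_j$ and applying (b) to its vertices at such a distance, we get
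\[
\sum_{j'\ne j}\Pr(R_j\cap R_{j'}\ne\emptyset)\le(2T+2)\cdot2L\beta=4L(T+1)^32^{-r}\le\tfrac18.
\]
The event $R_j\cap R_{j'}\ne\emptyset$ is mutually independent of the events of the same form involving neither $j$ nor $j'$. By Theorem~\ref{th:lll}, the sets $R_j$ can be chosen pairwise disjoint.
\end{proof}

The second lemma gives a spanning forest in which any small set of vertices can be joined to the roots using few vertices.

\begin{lemma}\label{lem:forest}
Let $\rho=2^I$ with $I\ge1$ an integer, and let $J$ be a graph with minimum degree at least $3$ and girth greater than $2\rho$. Then $J$ contains rooted forests $F_I\subseteq\dots\subseteq F_0\subseteq F$, all with the same roots, such that
\begin{enumerate}[\rm(i)]
\item each tree of $F_I$ has $2^{\rho/2}$ vertices;
\item $F$ is spanning and its trees have depth at most $5\rho$;
\item for $0\le i\le I$, each vertex is joined to $F_i$ by a path of $F$ of length less than $2^{i+2}$, and
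\[
|F_i|\le\Bigl(2^{-\rho/2}+\sum_{k=i}^{I-1}2^{k+2-2^k}\Bigr)|J|.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For $0\le i\le I$, let $S_i$ be a maximal set of vertices at pairwise distance greater than $2^{i+1}$. The balls of radius $2^i$ around these vertices are disjoint and have at least $2^{2^i}$ vertices each, so $|S_i|\le2^{-2^i}|J|$. Put $S_{-1}=V(J)$.

To form $F_I$, take for each $y\in S_I$ a tree rooted at $y$ with depth at most $\rho$ and exactly $2^{\rho/2}$ vertices. Then proceed for $i=I-1,\dots,-1$. As $F_{i+1}$ contains $S_{i+1}$, a breadth-first forest grown from $V(F_{i+1})$ is spanning and has depth at most $2^{i+2}$. Obtain $F_i$ by adding to $F_{i+1}$ the paths of that forest leading to the vertices of $S_i$. This adds at most $2^{i+2}|S_i|$ vertices.

Let $F=F_{-1}$. In $F$, every vertex reaches $F_i$ in at most $\sum_{k=-1}^{i-1}2^{k+2}<2^{i+2}$ steps, and hence reaches a root in at most $4\rho+\rho$ steps.
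\end{proof}

In the rest of this subsection $g$ is sufficiently large, implicit constants are absolute, and $o(\cdot)$ refers to $g\to\infty$. \emph{We fix a graph $G$ with minimum degree at least $3$, girth at least $g$, and no $K_h$ minor, where $h=\lceil g2^{g/4}\rceil$.}

\begin{lemma}\label{lem:hubs}
The set $Z$ of the vertices of $G$ with degree greater than $g^{10}$ satisfies $\sum_{z\in Z}\deg z\le|G|/g$.
\end{lemma}
\begin{proof}
Let $s$ be this sum, and suppose that $s>|G|/g$. Put $j=\lceil\log_2(2g)\rceil$, and grow a breadth-first forest $F$ from $Z$ up to depth $j+1$. A \emph{link} is an edge outside $F$ with both ends in $F$. A \emph{branch} consists of a child of a root together with its descendants.

In a branch containing no end of a link, each vertex of depth at most $j$ has at least two children. Such a branch has at least $2^j\ge2g$ vertices, so there are fewer than $s/2$ of them. Each of the $s$ incidences between a vertex of $Z$ and an edge either is an end of a link or starts its own branch. Hence there are at least $s/4$ links.

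Contract the trees of $F$ and keep the links as edges. A cycle of length $k\ge1$ in the resulting multigraph lifts to a cycle of length at most $k(2j+3)$ in $G$. So this multigraph is simple and has girth at least $(1-o(1))g/(2\log_2g)$. It has at most $s/g^{10}$ vertices, and thus a subgraph with minimum degree at least $g^{10}/4$. By Theorem~\ref{th:ko}, $G$ has a minor with minimum degree at least $2^{(5/4-o(1))g}$. This contradicts Theorem~\ref{th:free}(i).
\end{proof}

We now extract an expander by an extremal choice, in the manner of Koml\'os and Szemer\'edi \cite{KS}.

\begin{lemma}\label{lem:exp}
The graph $G$ has a subgraph $H$, of order $n$, such that
\begin{enumerate}[\rm(i)]
\item $H$ has average degree at least $3-3/g$, and $n\ge2^{g/2}/8$;
\item $H$ has minimum degree at least $2$, and no path formed by three vertices of degree $2$;
\item $H$ is a $g^{10}$-expander;
\item $\sum_{v}|\deg_Hv-3|=o(n)$.
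\end{enumerate}
\end{lemma}
\begin{proof}
For a graph $J$ and a real $x\ge1$, define
\[
\df(J)=\sum_{v\in V(J)}\max(0,3-\deg_Jv),\qquad
\varepsilon(x)=\frac1g\Bigl(2+\frac1{\log_2(2x)}\Bigr).
\]
The function $\varepsilon$ is decreasing, with values between $2/g$ and $3/g$. By Lemma~\ref{lem:hubs}, $\df(G-Z)\le|G|/g\le2|G-Z|/g$. So we can choose a nonempty induced subgraph $H$ of $G-Z$ of least order $n$ such that $\df(H)\le\varepsilon(n)n$.

Its average degree is at least $3-3/g$, and Theorem~\ref{th:ahl} gives $n\ge(2-3/g)^{g/2-1}\ge2^{g/2}/8$. This is (i). Deleting a vertex of degree at most one, or a path of three vertices of degree two, would decrease $\df(H)$ by at least $1\ge3\varepsilon(n)$. The minimality of $n$ therefore gives (ii).

Let $A\subseteq V(H)$ with $0<|A|\le n/2$. By minimality again,
\[
\varepsilon(n/2)|A|+\varepsilon(n)|\overline A|<\df(H[A])+\df(H[\overline A])\le\varepsilon(n)n+2e(A,\overline A),
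\]
whence
\begin{equation}\label{eq:exp}
e(A,\overline A)\ge\frac{|A|}{2g\log_2n\,\log_2(2n)}.
\end{equation}
Let $S$ be a separator of $H$ given by Theorem~\ref{th:free}(ii). Either $|S|\ge n/6$, or some union $A$ of components of $H-S$ has size between $n/6$ and $2n/3$. In the second case $e(A,\overline A)\le g^{10}|S|$, and we apply \eqref{eq:exp} to the smaller of $A$ and $\overline A$. In both cases $|S|=\Omega(n/(g^{11}\log^2n))$. It follows that $n/\log^5n=O(g^{22}h^2)$, so $n\le2^{g/2+o(g)}$. Together with \eqref{eq:exp}, this proves (iii).

By Theorem~\ref{th:ahl}, the bound on $n$ also shows that $H$ has average degree at most $3+o(1)$. As the sum in (iv) equals $2\|H\|-3n+2\df(H)$, it is $o(n)$.
\end{proof}

The next lemma performs the splitting, using the sprinkling technique of \cite{AKS}. From now on, $D=2^{62}$.

\begin{lemma}\label{lem:split}
The graph $H$ has a minor $H'$ with order $N=\Omega(n)$, girth $\Omega(g)$, and maximum degree $g^{O(1)}$, which contains vertex-disjoint induced subgraphs $B$ and $U$ such that
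\begin{enumerate}[\rm(i)]
\item every vertex of $H'$ has at least three neighbors in $B$;
\item $B$ is a $g^{O(1)}$-expander;
\item $U$ has maximum degree at most $D$, and $\|U\|\ge3N$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Contraction.} Take a maximal set of vertices of $H$ at pairwise distance greater than $60$, and grow a spanning breadth-first forest from it. Its trees are induced, have depth at most $60$, and contain the ball of radius $30$ around their root. Let $H'$ be obtained by contracting them, and let $L=g^{620}$. No parallel edges arise, the girth of $H'$ is at least $g/121$, and $H'$ is an $L$-expander.

By Lemma~\ref{lem:exp}(ii), the spheres around a root at least double in size every three steps up to radius $30$. So at least $2^{10}$ edges leave the ball of that radius. The number of edges leaving an induced tree $T$ is $2+\sum_{v\in T}(\deg_Hv-2)$, which does not decrease when $T$ grows. Thus $H'$ has minimum degree at least $2^{10}$.

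Call a tree of the forest \emph{exceptional} if it contains a vertex of degree at least $4$ in $H$. By Lemma~\ref{lem:exp}(iv), the degrees of all such vertices add up to $o(n)$. Every other vertex of an exceptional tree is reached from one of them by a path of length at most $120$ whose remaining vertices have degree at most $3$. So the degrees of all vertices in exceptional trees add up to $o(n)$ as well. A non-exceptional tree has at most $D$ vertices, and at most $D$ edges leave it. Hence $N\ge(1-o(1))n/D$, and only $o(N)$ edges of $H'$ have an end of degree greater than $D$.

\smallskip
\emph{Choice of $B$ and $U$.} We identify induced subgraphs of $H'$ with their vertex sets. Let $R_0$ and $R_1$ be independent random sets, each containing every vertex independently with probability $1/4$. Obtain $B_0$ from $R_0$ by adding three neighbors of every vertex that has fewer than three neighbors in $R_0$. Let $B=B_0\cup R_1$, so that (i) holds. Let $U$ consist of the vertices outside $B$ whose degree in $H'$ is at most $D$.

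A vertex has fewer than three neighbors in $R_0$ with probability at most $2^{20}(3/4)^{1022}<2^{-400}$. Therefore
\[
\mathbb E\|U\|\ge(3/4)^4(2^9-o(1))N-3D2^{-400}N\ge4N.
\]
Since $\|U\|\le DN$, property (iii) holds with probability at least $1/D$. It now suffices to show that, given $B_0$, property (ii) holds with probability $1-o(1)$.

\smallskip
\emph{Expansion of $B$.} By Theorem~\ref{th:ahl}, the components of $B_0$ have more than $L^4$ vertices. Partition them into connected sets with sizes between $L^4$ and $2L^5$. To do so, repeatedly cut from a rooted spanning tree a lowest subtree with at least $L^4$ vertices, and merge the final remainder with the last piece. Add each vertex outside $B_0$ to a piece in which it has a neighbor in $B_0$. This partitions $V(H')$ into \emph{cells} with sizes between $L^4$ and $4L^6$. Whatever $R_1$ is, each cell meets $B$ in a connected set.

Let $A$ be a union of $j\ge1$ cells with $|A|\le N/2$. There is a matching of at least $|A|/(2L^2)\ge jL^2/2$ edges between $A$ and $\overline A$. Its edges lie inside $R_1$ independently with probability $1/16$. By the Chernoff bound, fewer than $|A|/(64L^2)$ of them do so with probability at most $e^{-jL^2/256}$. As $\sum_{j\ge1}N^je^{-jL^2/256}=o(1)$, with probability $1-o(1)$ every union $A$ of cells satisfies
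\begin{equation}\label{eq:cells}
e(A\cap B,B\setminus A)\ge\min(|A|,N-|A|)/(64L^2).
\end{equation}

Assume this, and let $S\subseteq B$ with $|S|\le|B|/2$. Put $m=e(S,B\setminus S)$, and let $A$ be the union of the cells meeting $S$. At most $m$ cells meet both $S$ and $B\setminus S$, so $|(A\cap B)\setminus S|\le4L^6m$. Consequently,
\[
e(A\cap B,B\setminus A)\le5L^7m\quad\text{and}\quad\min(|A|,N-|A|)\ge|S|-4L^6m.
\]
By \eqref{eq:cells}, $|S|\le L^{10}m$. So $B$ is an $L^{10}$-expander.
\end{proof}

We now create the adjacencies between colors. A random coloring of a forest makes most pairs of colors adjacent. We keep only the part of the forest needed for these adjacencies, and start again with a new forest in the unused part of the graph. Treating a shrinking set of missing pairs in successive stages is an idea that also appears in \cite{FKO}.

\begin{lemma}\label{lem:rounds}
For some $t=\Omega(\sqrt N)$, the graph $U$ contains vertex-disjoint trees, each with at least $2^{\sqrt g/2}$ vertices and each assigned one of $t$ colors, such that for any two distinct colors some edge of $U$ joins trees with these colors.
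\end{lemma}
\begin{proof}
Let $\rho=2^I$ satisfy $\sqrt g\le\rho<2\sqrt g$. Choose an absolute constant $i_0\in\mathbb N$, and then $t$, so that
\[
\sum_{k\ge i_0}(k+1)2^{k+2-2^k}\le\frac1{6D},\qquad
t=\left\lfloor\sqrt{\frac{N}{6D\,2^{i_0+4}}}\right\rfloor.
\]
Note that $t=\Omega(2^{g/4})$ and $t\le2^{g/2}$.

We add colored trees in rounds $j=0,1,\dots$. A pair of distinct colors is \emph{missing} if no edge joins two trees with these colors yet. We maintain that, at the start of round $j$, at most $4^{-j}t^2$ pairs are missing, and that the set $W$ of used vertices has size at most $N/(2D)$. We stop when no pair is missing, so there are at most $g$ rounds.

In round $j$, obtain $J$ from $U-W$ by deleting vertices of degree at most two as long as possible. Then $\|J\|\ge3N-D|W|-2N\ge N/2$. Apply Lemma~\ref{lem:forest} to $J$. As $\|F\|<|J|\le\frac23\|J\|$, the number $m$ of edges of $J$ outside $F$ is at least $N/6$. The girth of $J$ exceeds $20\rho+2$, so contracting the trees of $F$ gives a simple graph $Q$ with $m$ edges. Its maximum degree $\Delta$ is at most $D^{5\rho+2}\le t/2$.

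Color the vertices of $Q$ independently and uniformly with $t$ colors. Fix a pair of distinct colors, and let $Y$ count the edges of $Q$ whose ends get this pair. Its mean is $\mu=2m/t^2\ge8$. Disjoint edges behave independently, and two adjacent edges are both counted with probability $2/t^3$. Hence
\[
\operatorname{Var}Y\le\mu+4m\Delta/t^3\le2\mu,
\]
and Chebyshev's inequality gives $\Pr(Y=0)\le1/4$. So there is a coloring in which at least three quarters of the missing pairs appear on edges of $Q$. Select one edge of $J$ for each of these pairs.

Let $i=\min(i_0+j,I)$. Keep $F_i$, together with the paths of $F$ that join the ends of the selected edges to $F_i$. In each tree of $F$, the part kept is a subtree with at least $2^{\rho/2}$ vertices. We add these subtrees to our family, with their colors. At most $4^{-j-1}t^2$ pairs are now missing.

By Lemma~\ref{lem:forest}(iii), the number of vertices used in this round is at most
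\[
|F_i|+2\cdot4^{-j}t^2\cdot2^{i+2}\le2^{-\rho/2}N+N\sum_{k\ge i_0+j}2^{k+2-2^k}+2^{i_0+3-j}t^2.
\]
So rounds $0,\dots,j$ together use at most
\[
g2^{-\rho/2}N+N\sum_{k\ge i_0}(k+1)2^{k+2-2^k}+2^{i_0+4}t^2\le\frac N{2D}
\]
vertices, as required.
\end{proof}

\ThmClique*
\begin{proof}
By taking $c$ small, we may assume that $g$ is large and that the graph has no $K_h$ minor. Take $H$, $H'$, $B$, $U$, and the colored trees from Lemmas~\ref{lem:exp}--\ref{lem:rounds}. Let $L=g^{O(1)}$ be such that $L\ge g$, $B$ is an $L$-expander, and $H'$ has maximum degree at most $L$. Put $r=\lceil20\log_2L\rceil=O(\log g)$.

Say that two vertices conflict if their distance in $H'$ is at most $4r+2$. A vertex conflicts with at most $L^{4r+3}=2^{O(\log^2g)}$ others, whereas each tree has at least $2^{\sqrt g/2}$ vertices. Split the vertex set of each tree into two nearly equal halves, and apply Theorem~\ref{th:haxell}. We get two vertices in each tree, with no conflict among all the chosen vertices. For each chosen vertex pick a neighbor in $B$, and call it a \emph{terminal} of the tree. The terminals are at pairwise distance greater than $4r$.

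For each color, list its trees in some order, and pair the second terminal of each tree with the first terminal of the next one. The graph $B$ has minimum degree at least $3$ and girth $\Omega(g)$. So Lemma~\ref{lem:link} joins all these pairs, for all colors at once, by disjoint paths of $B$.

The trees and the paths of one color form a connected subgraph of $H'$. These $t$ subgraphs are disjoint and pairwise adjacent. Hence $G$ has a $K_t$ minor with $t=\Omega(\sqrt N)=\Omega(\sqrt n)=\Omega(2^{g/4})$.
\end{proof}

\subsection{Classes with polynomial expansion}\label{sec:pol}

We now subdivide the graphs of Theorem~\ref{th:cage}, choosing their girth according to $p$.

\ThmPol*
\begin{proof}
For $p\ge2$, put $s=b\log_2(p\log_2p)\ge b$. Let $G_p=G^{(p)}$, where $G$ is given by Theorem~\ref{th:cage} for $g=\lceil3s\rceil$. By Lemma~\ref{lem:sub}, $G_p$ has girth at least $3s(p-1)$ and is not $p$-path degenerate. It remains to bound the expansion of $\mathscr C=\{G_p\colon p\ge2\}$.

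Let $x=r/(p-1)$. By Lemma~\ref{lem:sub}, there is an absolute constant $C_1$ such that
\[
\nabla_r(G_p)\le C_12^{\min(x,s)}.
\]
Since $p\le2(p-1)$ and $\log_2p\le s/b$, the inequality
\[
2^y\le\bigl(2(p-1)y/b\bigr)^b
\]
holds for $y=s$. It also holds for $y=b$. By the convexity of $y-b\log_2y$, it holds for all $y\in[b,s]$. If $x\ge b$, we apply it to $y=\min(x,s)$ and get $2^{\min(x,s)}\le(2r/b)^b$. If $x<b$, then $2^{\min(x,s)}\le2^b$. Thus $\nabla_r(G_p)\le C_1\bigl(2^b+(2r/b)^b\bigr)$ for all $p$ and $r$.
\end{proof}

\subsection{Minor-closed classes of graphs}\label{sec:minor}

Here a single cubic graph serves for all values of $p$.

\ThmMC*
\begin{proof}
For large $d$, apply Theorem~\ref{th:cage} with $g=\lfloor3\log_2((d-2)/\sqrt{C_0})\rfloor$. The resulting graph $G$ has at most $(d-2)^2$ vertices. By Lemma~\ref{lem:sub}, $G^{(p)}$ belongs to $\mathscr C_d$ and shows that $g(\mathscr C_d,p)\ge g\cdot(p-1)$. For bounded $d$, use $K_4^{(p)}\in\mathscr C_3$ and increase $C$.
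\end{proof}

\ThmKk*
\begin{proof}
The graphs of $\mathscr C_{k-2}$ have no $K_k$ minor, so the lower bound follows from Theorem~\ref{th:mc}.

For the upper bound, let $G$ be $K_k$-minor free and not $p$-path degenerate. We may assume $\girth(G)>2(p-1)$. By Lemma~\ref{lem:obs}, $G$ has a minor $G'$ with minimum degree at least $3$ and girth $g\ge\girth(G)/(p-1)$. Theorem~\ref{th:clique} gives $c2^{g/4}<k$, that is, $g<4\log_2k-4\log_2c$.
\end{proof}

\begin{remark}\label{rem:moore}
Suppose that $g(K_k,2)\ge4\log_2k-O(1)$ for infinitely many $k$. Then, for arbitrarily large $g$, there is a graph with minimum degree at least $3$ and girth at least $g$ whose complete minors have order $O(2^{g/4})$. The proof of Theorem~\ref{th:clique} finds in it a subgraph $H$ with average degree at least $3-3/g$ and a complete minor of order $\Omega(\sqrt{|H|})$. Hence $|H|=O(2^{g/2})$, and $H$ meets the bound of Theorem~\ref{th:ahl} up to a constant factor.
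\end{remark}

\section{Applications}\label{sec:app}

The parameter $\arb_r(G)$ is the least number of colors in an edge coloring that gives each cycle $C$ at least $\min(|C|,r+1)$ colors. The parameter $\mathrm a'_r(G)$ is defined in the same way, with proper edge colorings and $\min(|C|,r)$. Finally, $\wcol_r(G)$ is the least $w$ for which the vertices can be ordered so that, for every vertex $v$, at most $w$ vertices occur as the minimum of a path of length at most $r$ starting at $v$.

\begin{corollary}\label{cor:app}
Let $k\ge5$ and $r\ge1$, and put $\gamma_k=4\log_2k+C$, with $C$ as in Theorem~\ref{th:kk}. Let $G$ be a $K_k$-minor free graph with maximum degree $\Delta$ that contains a cycle.
\begin{enumerate}[\rm(i)]
\item If $\girth(G)>\gamma_kr$, then $\arb_r(G)=r+1$.
\item If $\girth(G)>\gamma_kr$ and $r,\Delta\ge3$, then $\mathrm a'_r(G)=\max(\Delta,r)$.
\item If $\girth(G)>\gamma_k(4r-1)$, then $\wcol_r(G)\le r+2$.
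\end{enumerate}
\end{corollary}
\begin{proof}
By Theorem~\ref{th:kk}, $G$ is $(r+1)$-path degenerate in (i) and (ii), and $4r$-path degenerate in (iii). These degeneracy conditions imply the three conclusions by Theorem 4.1, Theorem 4.5, and Lemma 4.10 of \cite{LO}, respectively.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKS} M.~Ajtai, J.~Koml\'os, and E.~Szemer\'edi, \emph{Largest random component of a $k$-cube}, Combinatorica \textbf{2} (1982), 1--7.

\bibitem{AHL} N.~Alon, S.~Hoory, and N.~Linial, \emph{The Moore bound for irregular graphs}, Graphs Combin. \textbf{18} (2002), 53--57.

\bibitem{BC} C.~Ballantine and D.~Ciubotaru, \emph{Ramanujan bigraphs associated with $SU(3)$ over a $p$-adic field}, arXiv:1005.3504, 2010.

\bibitem{BH} N.~L. Biggs and M.~J. Hoare, \emph{The sextet construction for cubic graphs}, Combinatorica \textbf{3} (1983), 153--165.

\bibitem{B} B.~Bollob\'as, \emph{Extremal graph theory}, Academic Press, 1978.

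\bibitem{BFU} A.~Z. Broder, A.~M. Frieze, and E.~Upfal, \emph{Static and dynamic path selection on expander graphs: a random walk approach}, Random Structures Algorithms \textbf{14} (1999), 87--109.

\bibitem{CLS} J.~Conroy, H.~Le, and J.~Spalding-Jamieson, \emph{$K_h$-minor-free graphs have balanced separators of size $O(h\sqrt n)$}, arXiv:2611.00663, 2026.

\bibitem{DMZ} R.~Dalal, A.~M\'inguez, and J.~Zou, \emph{Ramanujan complexes from unitary groups over number fields}, arXiv:2603.06156, 2026.

\bibitem{DR} R.~Diestel and C.~Rempel, \emph{Dense minors in graphs of large girth}, Combinatorica \textbf{25} (2004), 111--116.

\bibitem{DA} Double Agent, construction of regular graphs of large girth, 2026; cited from \cite[Lemma 5]{KR}.

\bibitem{FKO} N.~Fountoulakis, D.~K\"uhn, and D.~Osthus, \emph{Minors in random regular graphs}, Random Structures Algorithms \textbf{35} (2009), 444--463.

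\bibitem{H} P.~E. Haxell, \emph{A note on vertex list colouring}, Combin. Probab. Comput. \textbf{10} (2001), 345--347.

\bibitem{KR} A.~Kadria and L.~Roditty, \emph{A tight space lower bound for pivot-based distance oracles}, arXiv:2610.29624, 2026.

\bibitem{KP} T.~Kaletha and G.~Prasad, \emph{Bruhat--Tits theory: a new approach}, Cambridge University Press, 2023.

\bibitem{KS} J.~Koml\'os and E.~Szemer\'edi, \emph{Topological cliques in graphs II}, Combin. Probab. Comput. \textbf{5} (1996), 79--90.

\bibitem{K} A.~V. Kostochka, \emph{Lower bound of the Hadwiger number of graphs by their average degree}, Combinatorica \textbf{4} (1984), 307--316.

\bibitem{KN} M.~Krivelevich and R.~Nenadov, \emph{Complete minors in graphs without sparse cuts}, Int. Math. Res. Not. (2021), no.~12, 8996--9015.

\bibitem{KO} D.~K\"uhn and D.~Osthus, \emph{Minors in graphs of large girth}, Random Structures Algorithms \textbf{22} (2003), 213--225.

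\bibitem{Lin} X.~Lin, \emph{On separators in $K_h$-minor-free graphs}, arXiv:2610.40270, 2026.

\bibitem{LO} Y.~Lin and P.~Ossona de Mendez, \emph{Path degeneracy and applications}, arXiv:2503.18614, 2025.

\bibitem{LPS} A.~Lubotzky, R.~Phillips, and P.~Sarnak, \emph{Ramanujan graphs}, Combinatorica \textbf{8} (1988), 261--277.

\bibitem{MR} M.~Molloy and B.~Reed, \emph{Graph colouring and the probabilistic method}, Springer, 2002.

\bibitem{NO} J.~Ne\v set\v ril and P.~Ossona de Mendez, \emph{A note on circular chromatic number of graphs with large girth and similar problems}, J. Graph Theory \textbf{80} (2015), 268--276.

\bibitem{PR} V.~Platonov and A.~Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem{PRS} S.~Plotkin, S.~Rao, and W.~D. Smith, \emph{Shallow excluded minors and improved graph decompositions}, Proc. 5th ACM--SIAM Symposium on Discrete Algorithms, 1994, 462--470.

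\bibitem{R} I.~Reiner, \emph{Maximal orders}, Academic Press, 1975.

\bibitem{SJ} A.~Sinclair and M.~Jerrum, \emph{Approximate counting, uniform generation and rapidly mixing Markov chains}, Inform. and Comput. \textbf{82} (1989), 93--133.

\bibitem{T} A.~Thomason, \emph{An extremal function for contractions of graphs}, Math. Proc. Cambridge Philos. Soc. \textbf{95} (1984), 261--265.

\bibitem{Tits} J.~Tits, \emph{Reductive groups over local fields}, Proc. Sympos. Pure Math. \textbf{33}, Part 1, Amer. Math. Soc., 1979, 29--69.

\bibitem{W} A.~Weiss, \emph{Girths of bipartite sextet graphs}, Combinatorica \textbf{4} (1984), 241--245.

\end{thebibliography}

\end{document}
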